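\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\X}{\mathcal X}
\newcommand{\F}{\mathcal F}
\newcommand{\PP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}

\title[Sign changes and nondegeneracy without extension]
{Sign changes and nondegeneracy for integro-differential equations without an extension problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{integro-differential operators, oscillation theory, ground states, nondegeneracy, uniqueness}

\begin{document}

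\begin{abstract}
We study the equation $L\varphi-c(x)\varphi=0$ in $\R^n$, where $L$ is an integro-differential operator and $L-c$ has one negative eigenvalue. On the line we prove that solutions change sign at most twice whenever the kernel is strictly log-convex. In higher dimensions, under a related convexity condition and for radially decreasing $c$, the radial solution is unique and changes sign once. For the fractional Laplacian these are theorems of Frank--Lenzmann and Frank--Lenzmann--Silvestre, proved with the Caffarelli--Silvestre extension. Our kernels need not admit an extension, and the proof rests on an inequality between four points. As an application, in every dimension, the ground states of $Lu+\omega u=u^p$ that are stable at fixed mass are nondegenerate. Least action solutions are nondegenerate for almost every $\omega$ and, if $p\ge2$, unique for all but countably many $\omega$. Uniqueness for every $\omega$ is false. On the line, one more monotonicity condition gives the nondegeneracy of all ground states of Morse index one.
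\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns the bounded solutions of the linear equation
\begin{equation}\label{lin}
L\varphi-c(x)\varphi=0\quad\text{in }\R^n,
\end{equation}
where
\[
Lu(x)=\mathrm{P.V.}\int_{\R^n}\big(u(x)-u(y)\big)K(x-y)\,dy .
\]
We consider the case in which $L-c$ has exactly one negative eigenvalue. Solutions are then second eigenfunctions, and they change sign. For an ordinary differential equation, Sturm's theorem counts their zeros. Our aim is a substitute for that theorem which holds for general kernels.

The question comes from the semilinear equation
\begin{equation}\label{semi}
Lu=f(u)\quad\text{in }\R^n .
\end{equation}
A \emph{ground state} is a bounded, positive, radial solution that decreases to zero at infinity. It is \emph{nondegenerate} if the bounded solutions of $L\varphi=f'(u)\varphi$ are the linear combinations of $\partial_1u,\dots,\partial_nu$. This property is the starting point for the stability and blow-up theory of solitary waves and for gluing constructions.

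For $L=(-\Delta)^s$ and power nonlinearities, ground states of Morse index one are nondegenerate and unique, by the theorems of Frank and Lenzmann \cite{FL} ($n=1$) and of Frank, Lenzmann, and Silvestre \cite{FLS} ($n\ge1$). The decisive step there is a bound for the number of sign changes in \eqref{lin}, obtained by counting the nodal domains of the extension of Caffarelli and Silvestre \cite{CS}. Such an extension is available for complete Bernstein functions of the Laplacian \cite{KM}, whose kernels are real analytic away from the origin. Later works also deal with specific operators. Fall and Weth \cite{FW} and Jiang, Zeng, and Zhou \cite{JZZ} remove the assumption on the Morse index for $(-\Delta)^s$ on the line and certain nonlinearities. Su, Zhang, and Zhang \cite{SZZ} treat $-\Delta+(-\Delta)^s$ on the line, and Lv \cite{Lv} treats the pseudo-relativistic operator.

For general kernels the closest result is due to Felipe-Navarro \cite{FN}. He takes $n=1$ and a decreasing kernel comparable to $|z|^{-1-2s}$ with $s\geq1/2$, and proves that $u'$ spans the bounded \emph{odd} solutions of the linearized equation. He leaves the even solutions open and observes that they call for a different argument. We give such an argument here, in every dimension.

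We always assume that $K(z)=K(|z|)$ is positive and strictly decreasing in $r=|z|$, and that
\begin{equation}\tag{K1}\label{K1}
\int_{\R^n}\min\{1,|z|^2\}K(z)\,dz<\infty,\qquad K(z)\ge\frac{\lambda}{|z|^{n+2s}}\quad\text{for }|z|\le1,
\end{equation}
for some $\lambda>0$ and $s\in(0,1)$. Our structural hypothesis is
\begin{equation}\tag{K2}\label{K2}
\begin{cases}
\log K(r)\text{ is strictly convex}&\text{if }n=1,\\
K\in C^2(\R^n\setminus\{0\}),\ \ \Delta K/K\text{ is positive and strictly decreasing}&\text{if }n\ge2.
\end{cases}
\end{equation}
For $n=2$ we include in \eqref{K2} the convexity of $\log(rK(r))$. These conditions hold for the fractional Laplacian, for sums of fractional Laplacians, and for the tempered kernel $r^{-n-2s}e^{-r}$. Unlike the existence of an extension, they survive perturbation. They hold for
\[
K(r)=r^{-n-2s}e^{h(\log r)}
\]
whenever $h$ is bounded and $h',h'',h'''$ are uniformly small, so $K$ need not be analytic.

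The potential is assumed to satisfy
\begin{equation}\label{pot}
c\in L^\infty(\R^n),\qquad c\le-c_0<0\quad\text{outside a ball}.
\end{equation}
The \emph{Morse index} of $L-c$ is its number of negative eigenvalues in $L^2(\R^n)$. Our first result requires no symmetry or monotonicity of $c$.

\begin{theorem}\label{T1}
Let $n=1$, and assume \eqref{K1}, \eqref{K2}, and \eqref{pot}. Suppose that $L-c$ has Morse index one.

Then every bounded solution $\varphi\not\equiv0$ of \eqref{lin} changes sign once or twice, and vanishes on no interval. The bounded solutions form a space of dimension at most two.
\end{theorem}

In higher dimensions we obtain the oscillation theorem of \cite{FLS} for our class of kernels.

\begin{theorem}\label{T2}
Let $n\ge2$, and assume \eqref{K1}, \eqref{K2}, and \eqref{pot}. Suppose that $c$ is radial and nonincreasing, and that $L-c$ has exactly one negative eigenvalue on radial functions.

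Then, up to a multiplicative constant, \eqref{lin} has at most one bounded radial solution $\varphi\not\equiv0$. It changes sign exactly once as a function of $|x|$.
\end{theorem}

The proofs use no auxiliary local problem. Take four points on a line, or four concentric spheres. Under \eqref{K2}, the product of the interactions is smallest when the four are matched in the interlaced way (Lemma~\ref{four}). We show that this inequality alone forces the second eigenvector of a symmetric matrix to change sign at most twice (Proposition~\ref{matrix}). A Galerkin approximation built on the nodal intervals of $\varphi$ then transfers the bound to \eqref{lin}. In the radial case a continuity argument removes one of the two sign changes.

Four-point inequalities of this form go back to Kalmanson \cite{Ka}. They are the conditions on the $2\times2$ minors in the theory of circular planar networks \cite{CIM}, and Proposition~\ref{matrix} is in the spirit of Colin de Verdi\`ere's work on second eigenvectors of planar graphs \cite{CdV}. The point here is that the higher minors, which a planar extension would also control, are not needed.

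We now turn to ground states. We assume that
\begin{equation}\label{nonlin}
f\in C^1([0,\infty)),\quad f(0)=0>f'(0),\quad f'(t)-\frac{f(t)}t\ \text{ is strictly increasing}.
\end{equation}
This covers $f(t)=t^p-\omega t$ for all $p>1$ and $\omega>0$, and also sums of powers. The Morse index of $u$ is that of $L-f'(u)$. We call $u$ \emph{stable at fixed mass} if the quadratic form of $L-f'(u)$ is nonnegative on the functions orthogonal to $u$. This is the second order condition for a local minimizer of the energy with prescribed $L^2$ norm, the variational problem that produces orbitally stable standing waves \cite{CL}.

\begin{theorem}\label{T3}
Let $n\ge1$, assume \eqref{K1}, \eqref{K2}, and \eqref{nonlin}, and let $u$ be a ground state of \eqref{semi}.
\begin{enumerate}
\item[(a)] If $u$ has Morse index one, then every bounded solution of $L\varphi=f'(u)\varphi$ with $\int\varphi u=0$ is a linear combination of $\partial_1u,\dots,\partial_nu$.
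\item[(b)] If $u$ is stable at fixed mass, then it is nondegenerate.
\end{enumerate}
\end{theorem}

For the fractional Laplacian, the condition $\int\varphi u=0$ in (a) follows from scale invariance, as in \cite{We,FL}. A general kernel has no such invariance, and the frequency becomes a true parameter. Consider
\begin{equation}\label{nls}
Lu+\omega u=u^p\quad\text{in }\R^n,\qquad \omega>0,\quad p>1 .
\end{equation}
A \emph{least action solution} is a positive solution that attains
\begin{equation}\label{S}
S(\omega)=\inf_{g\ne0}\frac{\langle Lg,g\rangle+\omega\|g\|_2^2}{\|g\|_{p+1}^2}.
\end{equation}

\begin{theorem}\label{T4}
Let $n\ge1$, assume \eqref{K1} and \eqref{K2}, and let $(n-2s)p<n+2s$.
\begin{enumerate}
\item[(a)] For almost every $\omega>0$, all least action solutions of \eqref{nls} are nondegenerate.
\item[(b)] If $p\ge2$, then for all $\omega>0$ outside a countable set the least action solution is unique up to translations.
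\end{enumerate}
\end{theorem}

When $K=|z|^{-n-2s}$, all frequencies are equivalent and the exceptional sets are empty. We thus recover the corresponding statements of \cite{FL,FLS} with neither the extension nor a continuation in $s$. In general the exceptional set in (b) cannot be removed, even for the kernels of \cite{FN}.

\begin{proposition}\label{P5}
Let $n=1$, $p\ge2$, $(1-2s)p<1+2s$, and $K(z)=\eps|z|^{-1-2s}+e^{-|z|}$. If $\eps>0$ is small, there is $\omega>0$ for which \eqref{nls} has two different even least action solutions.
\end{proposition}

Our last result replaces scale invariance by an inequality. It assumes neither stability nor minimality, and puts no upper bound on $p$.

\begin{theorem}\label{T6}
Let $n=1$, $p>1$, and $\omega>0$. Assume \eqref{K1}, \eqref{K2}, and that
\begin{equation}\tag{K3}\label{K3}
r\longmapsto\frac{rK(r)}{\omega+2\int_r^\infty K}\quad\text{is nonincreasing in }(0,\infty).
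\end{equation}

Then every ground state of \eqref{nls} with Morse index one is nondegenerate.
\end{theorem}

If $\log K$ is a convex function of $\log r$, then \eqref{K2} holds, and so does \eqref{K3} for every $\omega$. Indeed, both $1/(rK(r))$ and $\int_1^\infty K(tr)/K(r)\,dt$ are then nondecreasing. This includes the sums of fractional Laplacians considered in \cite{FN}, and nonsmooth kernels such as $\max\{r^{-1-2s_1},r^{-1-2s_2}\}$.

\begin{remark}
Condition \eqref{K2} is stronger than the monotonicity assumed in \cite{FN}, and we prove nothing for kernels that are only decreasing. We also make no claim about ground states of Morse index larger than one. For the fractional Laplacian itself, \cite{FW,JZZ} do exclude them in certain ranges.
\end{remark}

Section~\ref{s2} collects the preliminary facts and proves the four-point inequality. Section~\ref{s3} contains the result on matrices, and Section~\ref{s4} the proofs of Theorems~\ref{T1} and \ref{T2}. Ground states are treated in Section~\ref{s5}, and Theorem~\ref{T6} in Section~\ref{s6}.

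\section{Preliminary results: The quadratic form and a four-point inequality}\label{s2}

Set
\[
\E(g,h)=\frac12\iint\big(g(x)-g(y)\big)\big(h(x)-h(y)\big)K(x-y)\,dx\,dy,
\]
$\E(g)=\E(g,g)$, and $\HH=\{g\in L^2(\R^n):\E(g)<\infty\}$. By \eqref{K1}, the symbol of $L$ is at least $C^{-1}|\xi|^{2s}$ for $|\xi|\ge1$. Hence $\HH\subset H^s(\R^n)$, and bounded subsets of $\HH$ are precompact in $L^2_{\rm loc}$. Multiplication by a bounded Lipschitz function preserves $\HH$. By dominated convergence, $(g^\pm-\eps)^+\to g^\pm$ in $\HH$ as $\eps\downarrow0$. We will often use that
\begin{equation}\label{disj}
\E(g,h)=-\iint g(x)h(y)K(x-y)\,dx\,dy\qquad\text{if }g,h\ge0\text{ and }gh\equiv0 .
\end{equation}
For $g\ge0$, the symmetric decreasing rearrangement satisfies $\E(g^*)\le\E(g)$, with equality only if $g$ is a translate of $g^*$; see \cite[Appendix A]{FS}.

Let $Q(g,h)=\E(g,h)-\int cgh$ and $Q(g)=Q(g,g)$. Under \eqref{pot}, the function $\beta=(c+c_0)^+$ has compact support, and $Q(g)+\int\beta g^2$ is the square of an equivalent norm on $\HH$, not smaller than $c_0\|g\|_2^2$. Therefore $Q$ is weakly lower semicontinuous, and the spectrum of $L-c$ below $c_0$ is discrete. Since $K>0$, the lowest eigenvalue, if negative, is simple and has a positive eigenfunction. If $Q$ has index one on a subspace containing $e$, and $Q(e)<0$, then on that subspace
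\begin{equation}\label{lor}
Q(g)\ge0\ \text{ when }Q(e,g)=0,\qquad\text{and}\qquad Q(e,g)^2\ge Q(e)Q(g)\ \text{ for all }g.
\end{equation}

\begin{lemma}\label{reg}
Let $c\in L^\infty(\R^n)$.
\begin{enumerate}
\item[(a)] If $g\in\HH$ and $(L-c)g=h\in L^2\cap L^\infty$, then $g$ is continuous, tends to zero at infinity, and $\|g\|_\infty\le C(\|g\|_2+\|h\|_\infty)$. The constant depends only on $K$ and a bound for $\|c\|_\infty$.
\item[(b)] Under \eqref{pot}, the bounded distributional solutions of \eqref{lin} are exactly the elements of the kernel of $Q$, and they belong to $L^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The operator $e^{-tL}$ is the convolution with a probability density in $L^2$. By Trotter's formula, $|e^{-t(L-c)}g|\le e^{t\|c\|_\infty}e^{-tL}|g|$. The estimate follows from $g=e^{-(L-c)}g+\int_0^1e^{-t(L-c)}h\,dt$. Now $Lg$ is bounded, so $g$ is the uniform limit of $e^{-tL}g$ as $t\downarrow0$. These functions are continuous and vanish at infinity.

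(b) Write $c=\beta-V$, with $\beta$ as above and $c_0\le V\le M$. A bounded solution satisfies $\varphi=(L+M)^{-1}\big((M-V)\varphi+\beta\varphi\big)$. The operator $(L+M)^{-1}(M-V)$ is a strict contraction on both $L^1$ and $L^\infty$, and $\beta\varphi\in L^1\cap L^\infty$. Thus $\varphi\in L^1\cap L^\infty$, and then $\varphi\in\HH$. The converse follows from (a).
\end{proof}

We treat the line and the radial case together. If $n=1$, put $I=\R$, $\X=\HH$, and $k(r,\rho)=K(|r-\rho|)$. If $n\ge2$, put $I=(0,\infty)$, let $\X$ be the radial functions in $\HH$, and let $k(r,\rho)$ be the mean of $K(x-y)$ over $|x|=r$, $|y|=\rho$.

\begin{lemma}\label{four}
For $r_1<r_2<r_3<r_4$ in $I$, the numbers $k_{ij}=k(r_i,r_j)$ satisfy
\begin{equation}\label{4pt}
k_{13}k_{24}<k_{12}k_{34}\qquad\text{and}\qquad k_{13}k_{24}<k_{14}k_{23}.
\end{equation}
Moreover, for $r<\rho$, $k(r,\rho)$ is strictly increasing in $r$ and strictly decreasing in $\rho$.
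\end{lemma}

\begin{proof}
The first inequality follows from the last assertion. For $n=1$, that assertion is the monotonicity of $K$, and the second inequality is its strict log-convexity.

Let $n\ge2$ and $r<\rho$. The distance $z=|x-y|$ increases with $\rho$ when the directions of $x$ and $y$ are fixed, so $k$ decreases in $\rho$. As a radial function of $x\in B_\rho$, $k$ is $C^2$ and
\[
r^{1-n}\partial_r(r^{n-1}\partial_rk)=\overline W(r,\rho)\,k .
\]
Here $\overline W$ is the mean of $W=\Delta K/K$ with respect to the probability density on $(\rho-r,\rho+r)$ proportional to
\[
zK(z)\Big[\big(z^2-(\rho-r)^2\big)\big((\rho+r)^2-z^2\big)\Big]^{\frac{n-3}2}.
\]
Since $\overline W>0$, $k$ increases in $r$.

We claim that $\overline W$ is strictly decreasing in $\rho$. If $n\ge3$, the logarithm of the density has a nonnegative mixed derivative in $(z,\rho)$, and its support moves to the right as $\rho$ grows. Hence the law of $z$ increases stochastically, and strictly. If $n=2$, write $z=\rho+t$ with $|t|<r$. The density becomes
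\[
(\rho+t)K(\rho+t)\big[(r^2-t^2)(2\rho+t-r)(2\rho+t+r)\big]^{-1/2}.
\]
Its logarithm has a nonnegative mixed derivative in $(t,\rho)$, because $\log(zK)$ is convex. So the law of $t$ increases stochastically with $\rho$. In both cases the claim follows from the strict monotonicity of $W$.

Finally, let $A=k(\cdot,r_3)$ and $B=k(\cdot,r_4)$. On $(0,r_3)$,
\[
\big(r^{n-1}(A'B-AB')\big)'=r^{n-1}\big(\overline W(r,r_3)-\overline W(r,r_4)\big)AB>0 .
\]
Thus $A/B$ is strictly increasing, which is the second inequality in \eqref{4pt}.
\end{proof}

\section{The second eigenvector of some symmetric matrices}\label{s3}

We place the indices $1,\dots,N$ on a circle. A symmetric matrix $A$ is called \emph{admissible} if the numbers $k_{ij}=-A_{ij}$, $i\ne j$, are positive and satisfy \eqref{4pt} for any four indices taken in cyclic order. The diagonal is unrestricted. Note that \eqref{4pt} is invariant under cyclic permutations: it says that the crossing pairing has a smaller product than the other two.

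\begin{proposition}\label{matrix}
Let $A$ be admissible, $N\ge2$, and let $z$ be an eigenvector for its second lowest eigenvalue.

Then the positive entries of $z$ occupy an arc, and so do the negative ones. Each of the two gaps between these arcs contains at most one index.
\end{proposition}

\begin{proof}
By the Perron--Frobenius theorem, the lowest eigenvalue is simple and $z$ takes both signs. Call $z$ \emph{good} if the circle splits into an arc where $z\ge0$ and an arc where $z\le0$.

\emph{Step 1: a good second eigenvector satisfies the conclusion.} After a shift of the diagonal, $Az=0$ and $A$ has exactly one negative eigenvalue. Let $0$ denote an index with $z_0=0$. For disjoint sets of indices put
\[
\kappa_X=\sum_{i\in X}k_{0i}|z_i|,\qquad k_{XY}=\sum_{i\in X,\,j\in Y}k_{ij}|z_i||z_j| .
\]
Cut the circle at $0$. The nonzero entries then form two or three consecutive blocks of alternating sign.

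Suppose there are three, $X,Y,Z$. The equation $(Az)_0=0$ reads $\kappa_Y=\kappa_X+\kappa_Z$. Summing \eqref{4pt} gives $\kappa_Yk_{XZ}<\kappa_Xk_{YZ}$ and $\kappa_Yk_{XZ}<\kappa_Zk_{XY}$. Hence
\begin{equation}\label{three}
\frac{k_{XZ}}{k_{XY}}+\frac{k_{XZ}}{k_{YZ}}<1 .
\end{equation}
Since $Az=0$, the form of $A$ on the two vectors $z1_X$, $z1_Z$ has matrix
\begin{equation}\label{two}
\begin{pmatrix}k_{XZ}-k_{XY}&-k_{XZ}\\-k_{XZ}&k_{XZ}-k_{YZ}\end{pmatrix}.
\end{equation}
By \eqref{three} it is negative definite, a contradiction. So every zero lies in a gap between the positive block $X$ and the negative block $Y$.

If two zeros $0,0'$ lie in the same gap, we may take $0,0',X,Y$ in cyclic order. Then \eqref{4pt} gives $\kappa_X\kappa'_Y<\kappa_Y\kappa'_X$, where $\kappa'$ refers to $0'$. But the equations at $0$ and $0'$ say that $\kappa_X=\kappa_Y$ and $\kappa_X'=\kappa_Y'$. This proves Step 1.

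\emph{Step 2: all second eigenvectors are good.} Consider the pairs $(A,z)$ with $A$ admissible and $z$ a unit second eigenvector. Being good is a closed condition. It is also open, because any vector close to one satisfying the conclusion is good. The unit sphere of an eigenspace is connected or consists of two opposite points. So for each $A$, either all second eigenvectors are good or none is. By compactness of the sphere, both alternatives are closed conditions on $A$.

The admissible matrices form a convex set in the coordinates $(\log k_{ij},A_{ii})$. It is therefore enough to find one for which the first alternative holds. Take $k_{ij}=\sin^{-2}(\pi(i-j)/N)$, with zero row sums. Ptolemy's identity for the regular polygon gives \eqref{4pt}. The matrix is circulant, with eigenvalues $2l(N-l)$ for $l=0,\dots,N-1$. Its second eigenvectors are the multiples of $\cos(2\pi j/N+\theta)$, which are good.
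\end{proof}

\section{Sign changes: Proof of Theorems \ref{T1} and \ref{T2}}\label{s4}

We regard $I$ as a circle by joining its two ends. Suppose that $e_1,\dots,e_N\in\X$ are nonnegative, nonzero, and carried by disjoint arcs in cyclic order. By \eqref{disj} and Lemma~\ref{four}, the matrix $(Q(e_i,e_j))$ is then admissible.

Given a continuous $\varphi\in\X$ that vanishes at infinity and $\eps>0$, the \emph{$\eps$-pieces} of $\varphi$ are the nonzero functions $(|\varphi|-\eps)^+1_J$, where $J$ is a component of $\{\varphi\ne0\}\subset I$. By uniform continuity there are finitely many, and their supports are at positive distance from each other. Hence they belong to $\X$.

\begin{proposition}\label{osc}
Assume \eqref{pot} and that $Q$ has index one on $\X$. Let $\varphi\in\X\setminus\{0\}$ solve \eqref{lin}.

Then $\varphi$ changes sign once or twice in $I$, and vanishes on no interval.
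\end{proposition}

\begin{proof}
Let $E\subset\X$ be the space of solutions. Every nonzero element of $E$ is orthogonal to the positive first eigenfunction, so it changes sign. Testing the equation with $\varphi^\pm$ gives
\begin{equation}\label{pm}
Q(\varphi^+)=Q(\varphi^-)=Q(\varphi^+,\varphi^-)<0 .
\end{equation}
In particular $Q\le0$ on the span of $\varphi^+$ and $\varphi^-$, and $Q(|\varphi|)<0$.

\emph{Step 1: there is $\psi\in E\setminus\{0\}$, with at most two sign changes, which vanishes on $\{\varphi=0\}$ and is a constant multiple of $\varphi$ on each component of $\{\varphi\ne0\}$.}
Let $\X_\eps$ be the span of the $\eps$-pieces of $\varphi$. Let $\nu_\eps$ be the second eigenvalue of $Q$ on $\X_\eps$ with respect to the $L^2$ product, and $\psi_\eps$ an eigenfunction with $\|\psi_\eps\|_2=1$. The pieces are orthogonal in $L^2$, so Proposition~\ref{matrix} applies: $\psi_\eps$ changes sign at most twice.

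The index assumption gives $\nu_\eps\ge0$. Since $\X_\eps$ contains $(\varphi^\pm-\eps)^+$, \eqref{pm} and the min-max principle give $\nu_\eps\to0$. Along a sequence, $\psi_\eps\to\psi$ weakly in $\HH$, in $L^2_{\rm loc}$, and almost everywhere. From $Q(\psi_\eps)+\int\beta\psi_\eps^2\ge c_0$ we get $\psi\neq0$. Lower semicontinuity gives $Q(\psi)\le0$. Moreover
\[
Q\big(\psi_\eps,(|\varphi|-\eps)^+\big)=\nu_\eps\int\psi_\eps\,(|\varphi|-\eps)^+\longrightarrow0,
\]
so $Q(\psi,|\varphi|)=0$. By \eqref{lor}, $Q$ is nonnegative on the $Q$-orthogonal complement of $|\varphi|$. Hence $\psi$ is $Q$-orthogonal to that complement as well, that is, $\psi\in E$. The other properties pass to the limit.

\emph{Step 2: if $\psi\in E\setminus\{0\}$ changes sign at most twice, it vanishes on no interval.}
Suppose that $\psi=0$ on an open interval $J$, and cut the circle at $J$. Then $\psi$ splits into two or three blocks of alternating sign. The blocks belong to $\X$. Indeed, two blocks of the same sign are separated by $J$ on one side and by an interval where $\psi$ has the opposite sign on the other, so a Lipschitz cut-off separates them. To the absolute values of the blocks, add two nonnegative bumps supported in disjoint subintervals of $J$. The matrix of $Q$ on these functions is admissible. It has exactly one negative eigenvalue, by \eqref{pm} for $\psi$. The coordinates of $\psi$ form a null vector with two consecutive zero entries. This contradicts Proposition~\ref{matrix}.

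\emph{Step 3.} If an element of $E\setminus\{0\}$ vanished on an interval, so would the function associated with it in Step 1, against Step 2. Now take $\varphi$ and $\psi$ as in Step 1. For some constant $t$, the function $\psi-t\varphi\in E$ vanishes on a component of $\{\varphi\ne0\}$. Hence $\psi=t\varphi$, and $\varphi$ changes sign at most twice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Only the bound on the dimension remains. If the dimension were at least three, for each $\eps>0$ there would be a solution of unit norm with zero mean on $(-\eps,0)$ and on $(0,\eps)$. It changes sign in both intervals, so it has a single sign outside $[-\eps,\eps]$. As $\eps\to0$ we would obtain a nontrivial solution that does not change sign, which is impossible.
\end{proof}

In the radial case we still have to exclude the second sign change. We join the first eigenfunction to the second one through solutions of an equation with constant right-hand side. That constant acts as one more point, placed at infinity. The use of a continuity argument follows \cite{FLS}, where the parameter is $s$. The use of rearrangement to control the value at the origin is in the spirit of Fall and Weth \cite{FW2}.

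\begin{proof}[Proof of Theorem \ref{T2}]
Write $c=b-\omega$, where $\omega>0$ and $b\ge0$ is nonincreasing and tends to zero. Let $H=L-c$ act on radial functions, with first eigenvalue $\nu_1<0$ and first eigenfunction $\varphi_1>0$. Since $\varphi_1^*$ is also a first eigenfunction, $\varphi_1$ is nonincreasing. Let $\varphi\not\equiv0$ be a bounded radial solution.

\emph{Step 1: $\int\varphi\ne0$.} If $\varphi$ changes sign once, at $|x|=R$, then
\[
\varphi_1(R)\int\varphi=-\int\varphi\,\big(\varphi_1-\varphi_1(R)\big)\ne0 .
\]
Otherwise, by Proposition~\ref{osc}, it has three blocks $X,Y,Z$. Let $\kappa_X=\int_X|\varphi|$ and $k_{XY}=\int_X\int_Y|\varphi(x)||\varphi(y)|K(x-y)$, and similarly for the others. The monotonicity of $k$ gives $\kappa_Yk_{XZ}<\kappa_Xk_{YZ}$ and $\kappa_Yk_{XZ}<\kappa_Zk_{XY}$. If $\int\varphi=0$, then \eqref{three} holds. The matrix of $Q$ on $\varphi1_X,\varphi1_Z$, which is \eqref{two}, would be negative definite. This proves Step 1.

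It follows that $0$ is a simple eigenvalue of $H$. We may now replace $b$ by $(b-\frac1j)^++\frac1je^{-|x|}$, and adjust $\omega$ so that the second eigenvalue is again $0$. The second eigenfunctions converge to $\varphi$ in $L^2$ as $j\to\infty$. Thus we may assume that $b\in L^2$ and that $b$ is strictly decreasing.

\emph{Step 2: the family.} For $\nu\in(\nu_1,0)$ define
\[
h_\nu=-1-(H-\nu)^{-1}b,\qquad\text{so that}\qquad (H-\nu)h_\nu=-(\omega-\nu).
\]
Write $Q_\nu(g)=Q(g)-\nu\|g\|_2^2$. By Lemma~\ref{reg}, $h_\nu$ is continuous, tends to $-1$ at infinity, and depends continuously on $\nu$ in $L^\infty$. Integrating the eigenvalue equations gives $\int b\varphi_1=(\omega-\nu_1)\int\varphi_1$ and $\int b\varphi=\omega\int\varphi\neq0$. Normalize $\varphi_1$ and $\varphi$ in $L^2$. By the spectral theorem and Lemma~\ref{reg}, uniformly in $\R^n$,
\begin{equation}\label{ends}
(\nu-\nu_1)h_\nu\to\Big(\int b\varphi_1\Big)\varphi_1\ \text{ as }\nu\downarrow\nu_1,\qquad
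\nu h_\nu\to\Big(\int b\varphi\Big)\varphi\ \text{ as }\nu\uparrow0 .
\end{equation}
Also $\int h_\nu\varphi_1=\frac{\omega-\nu}{\nu-\nu_1}\int\varphi_1>0$. Hence $h_\nu^+$ is a nonzero element of $\X$ with compact support. Testing the equation with it gives $Q_\nu(h_\nu^+)<0$.

\emph{Step 3: $h=h_\nu$ does not take the signs $+,-,+$ at three increasing radii.}
For $0<\eps<1/2$ let $e_1,\dots,e_N$ be the $\eps$-pieces of $h$ on the bounded components of $\{h\ne0\}$, ordered by radius. Let $\X_\eps$ be their span, and let $g_\eps$ be $(|h|-\eps)^+$ on the unbounded component and zero elsewhere. All elements of $\X_\eps$ are supported in a fixed ball. The second eigenvalue of $Q_\nu$ on $\X_\eps$, if there is one, is at least $|\nu|$. For small $\eps$ the first one is negative and bounded away from zero, because $(h-\eps)^+\in\X_\eps$. Thus $Q_\nu$ is invertible on $\X_\eps$, with a bound from the dual norm to the norm of $\HH$ that is uniform in $\eps$.

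Let $w_\eps=\sum z_ie_i-g_\eps$ solve
\[
Q_\nu(w_\eps,\psi)=-(\omega-\nu)\int\psi\qquad\text{for all }\psi\in\X_\eps .
\]
Put $h^\eps=\sgn(h)(|h|-\eps)^+$. Then $w_\eps-h^\eps\in\X_\eps$, and
\[
Q_\nu(w_\eps-h^\eps,\psi)=Q_\nu(h-h^\eps,\psi)=o(1)\|\psi\|_{\HH},
\]
since $|h-h^\eps|\le\eps$ and $\E(h-h^\eps)\to0$. Hence $w_\eps\to h$ in $L^2_{\rm loc}$.

Border the matrix $(Q_\nu(e_i,e_j))$ with an index $N+1$, setting
\[
k_{i,N+1}=\iint e_i(x)g_\eps(y)K(x-y)\,dx\,dy+(\omega-\nu)\int e_i .
\]
The new matrix is admissible. Indeed, \eqref{4pt} is linear in the entries involving $N+1$. It holds for the first term by Lemma~\ref{four}, and for the second by the monotonicity of $k$. Choose the last diagonal entry so that $(z_1,\dots,z_N,-1)$ is a null vector. The bordered matrix then has the same index as the original one, namely one. By Proposition~\ref{matrix}, the indices with $z_i>0$ are consecutive. Step 3 follows as $\eps\to0$.

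\emph{Step 4: if $h=h_\nu$ is nonnegative in a ball $B_R$ and nonpositive outside, then $h(0)>0$.}
The function $F=K*h^-+\omega-\nu$ is positive and nondecreasing in $B_R$, by Lemma~\ref{four}. For nonnegative $\psi\in\X$ vanishing outside $B_R$, the equation and \eqref{disj} give $Q_\nu(h^+,\psi)=-\int F\psi$. Let $w=(h^+)^*$. Then
\[
Q_\nu(w)\le Q_\nu(h^+)=-\int Fh^+<0,\qquad 0<-Q_\nu(h^+,w)=\int Fw\le\int Fh^+ .
\]
By \eqref{lor}, this forces $Q_\nu(w)=Q_\nu(h^+)$, and hence $\int bw^2=\int b(h^+)^2$. Since $b$ is strictly decreasing, $h^+=w$. In particular $h(0)=\max h>0$.

\emph{Step 5.} The set of $\nu\in(\nu_1,0)$ with $h_\nu(0)>0$ is open, and it is nonempty by \eqref{ends}. For such $\nu$, Step 3 shows that $h_\nu$ has the sign pattern of Step 4. That pattern passes to limits within $(\nu_1,0)$, so the set is also closed, by Step 4. Therefore every $h_\nu$ changes sign once. By \eqref{ends}, so does $\varphi$.
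\end{proof}

\section{Ground states: Proof of Theorems \ref{T3} and \ref{T4} and Proposition \ref{P5}}\label{s5}

Let $u$ be a ground state, and let $Q$ be the form with $c=f'(u)$. The function $q(t)=f'(t)-f(t)/t$ is strictly increasing and tends to $0$ as $t\downarrow0$, so it is positive. Hence $f(t)/t$ and $f'=q+f/t$ are increasing, and $c$ is radially nonincreasing. Lemma~\ref{reg}, applied with the potential $f(u)/u$, shows that $u\in\HH\cap L^1$. Moreover,
\begin{equation}\label{Lu}
\big(L-f'(u)\big)u=-q(u)\,u,\qquad Q(u)<0 .
\end{equation}

The nonradial directions are handled by the usual reflection argument; compare \cite{FN,FW}.

\begin{lemma}\label{nonrad}
The derivatives $\partial_ju$ lie in the kernel of $Q$, and $u$ is strictly decreasing in $|x|$. If $u$ has Morse index one, every element of the kernel that is orthogonal to all the $\partial_ju$ is radial.
\end{lemma}

\begin{proof}
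The difference $g=u(\cdot+\tau)-u$ satisfies $\E(g)\le C\|g\|_2^2$. Since the symbol of $L$ tends to infinity, half of $\|g\|_2^2$ comes from a fixed ball of frequencies. Thus $\|g\|_{\HH}\le C|\tau|$, and we may differentiate the equation.

Fix a unit vector $e$, let $\bar y$ be the reflection of $y$ in $e^\perp$, and let $\Pi=\{x\cdot e>0\}$. For $x,y\in\Pi$ we have $J(x,y)=K(x-y)-K(x-\bar y)>0$. If $\partial_eu$ vanished on an open subset of $\Pi$, its equation would give $\int_\Pi J(x,y)\,\partial_eu(y)\,dy=0$ there. This is impossible, since $\partial_eu\le0$ in $\Pi$ and $\partial_eu\not\equiv0$. So $u$ is strictly decreasing.

For $g$ odd under the reflection,
\[
\E(g)=\iint_{\Pi\times\Pi}\big(g(x)-g(y)\big)^2J(x,y)\,dx\,dy+4\iint_{\Pi\times\Pi}g(x)^2K(x-\bar y)\,dx\,dy .
\]
If the Morse index is one, the first eigenfunction is radial and $Q\ge0$ on odd functions. Replacing $g$ by $|g|$ in $\Pi$ lowers $Q$ strictly unless $g$ has one sign there. Hence every odd element of the kernel has one sign in $\Pi$, and these elements form a space of dimension one, spanned by $\partial_eu$. If $\varphi$ is in the kernel and orthogonal to $\partial_eu$, its odd part therefore vanishes. As $e$ is arbitrary, $\varphi$ is radial.
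\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
(a) After subtracting derivatives of $u$, we may assume that $\varphi$ is radial. Suppose $\varphi\not\equiv0$. It changes sign exactly once in $|x|$, say at $R$. For $n\ge2$ this is Theorem~\ref{T2}. For $n=1$ it follows from Theorem~\ref{T1}, because $\varphi$ is even. By \eqref{Lu}, $\int\varphi\,q(u)u=0$. Together with $\int\varphi u=0$, this gives
\[
\int\varphi\,u\,\big(q(u)-q(u(R))\big)=0 .
\]
The integrand has one sign and is not identically zero, a contradiction.

(b) Stability and \eqref{Lu} imply that the Morse index is one. If an element $\varphi$ of the kernel had $\int\varphi u\ne0$, some $u+t\varphi$ would be orthogonal to $u$, with $Q(u+t\varphi)=Q(u)<0$. So (a) applies to the whole kernel.
\end{proof}

We recall some standard facts about \eqref{S} for subcritical $p$. The infimum is attained, because bounded sets of symmetric decreasing functions in $\HH$ are precompact in $L^{p+1}$. By the strict rearrangement inequality and Moser iteration, every least action solution is a translate of a ground state. It satisfies $\|u\|_{p+1}^{p-1}=S(\omega)$, and the second variation gives
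\begin{equation}\label{second}
Q(g)\ge0\quad\text{whenever}\quad\int u^pg=0 .
\end{equation}
Thus $u$ has Morse index one. The function $S$ is concave, being an infimum of affine functions. At a point of differentiability, every least action solution satisfies
\begin{equation}\label{Sprime}
S'(\omega)=\|u\|_2^2/\|u\|_{p+1}^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{T4}]
(a) At almost every $\omega$, the concave function $S$ has a second order Taylor expansion. Fix such an $\omega$, and let $\varphi$ be in the kernel of $Q$. Then $\int u^p\varphi=0$ by \eqref{Lu}. It follows that the quotient in \eqref{S} equals $S(\omega)+o(t^2)$ at $u+t\varphi$. Using the same test function at the frequency $\omega+\eps t$, we get
\[
S(\omega+\eps t)\le S(\omega)+\eps t\,S'(\omega)+2\eps t^2\,\frac{\int u\varphi}{\|u\|_{p+1}^2}+o(t^2).
\]
Hence $\frac12S''(\omega)\eps^2\le2\eps\|u\|_{p+1}^{-2}\int u\varphi$ for every $\eps\in\R$. So $\int u\varphi=0$, and Theorem~\ref{T3}(a) applies.

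(b) The function $S$ is differentiable outside a countable set. At a point of differentiability, let $u_1\ne u_2$ be radial least action solutions. They have the same $L^{p+1}$ norm and, by \eqref{Sprime}, the same $L^2$ norm. The difference $d=u_1-u_2$ solves \eqref{lin} with the nonincreasing potential
\[
c=p\int_0^1(u_2+td)^{p-1}dt-\omega\ \le\ \frac p2\big(u_1^{p-1}+u_2^{p-1}\big)-\omega .
\]
The inequality uses $p\ge2$. By \eqref{second}, the form $Q$ of $L-c$ is nonnegative on
\[
Y=\Big\{g:\int u_1^pg=\int u_2^pg=0\Big\}.
\]
Now $d$ is in the kernel of $Q$, and $d\notin Y$ because $\int(u_1^p-u_2^p)d>0$. Thus $Q\ge0$ on $Y+\R d$, which has codimension at most one. Since $d$ changes sign, $Q(|d|)<0$, and the index is exactly one.

By Theorems~\ref{T1} and \ref{T2}, $d$ changes sign once in $|x|$, say at $R$. We have $u_1^{p+1}-u_2^{p+1}=\Theta\,(u_1^2-u_2^2)$, where
\[
\Theta=\frac{p+1}2\int_0^1\big(tu_1^2+(1-t)u_2^2\big)^{\frac{p-1}2}dt
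\]
is strictly decreasing in $|x|$. So $\int(\Theta-\Theta(R))(u_1^2-u_2^2)\ne0$. This contradicts the equality of the two norms.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P5}]
Let $0<\omega\le1$, and let $g$ be a symmetric decreasing minimizer of \eqref{S} with $\|g\|_{p+1}=1$. Write $g=g_1+g_2$, where $g_1$ carries the frequencies $|\xi|\le1$ and $g_2$ the others. The two parts are orthogonal both for $\E$ and in $L^2$. Applying the definition of $S$ to each of them gives
\begin{equation}\label{split}
\|g_1\|_{p+1}^2+\|g_2\|_{p+1}^2\le1 .
\end{equation}
The kernel $e^{-|z|}$ has the bounded symbol $2\xi^2/(1+\xi^2)$. Concentrated test functions therefore show that $S(\omega)\le S(1)\to0$ as $\eps\to0$. This symbol is at least $\min\{\xi^2,1\}$, so $\|g_1'\|_2^2+\|g_2\|_2^2\le S(1)$. By \eqref{split} and the Gagliardo--Nirenberg inequality, $\|g_1\|_\infty\to0$ as well, uniformly in $\omega$. Since $p\ge2$,
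\[
\int\big(|g_1|^p|g_2|+|g_1||g_2|^p\big)\le\|g_1\|_{2p}^p\|g_2\|_2+\|g_1\|_\infty\|g_2\|_p^p\longrightarrow0 .
\]
Hence $\|g_1\|_{p+1}^{p+1}+\|g_2\|_{p+1}^{p+1}\to1$. Together with \eqref{split}, this shows that $\|g_1\|_{p+1}\ne1/2$ when $\eps$ is small.

For $\omega=1$ we have $\|g_1\|_{p+1}\le C\|g\|_2\le CS(1)^{1/2}<1/2$, if $\eps$ is small. Fix such an $\eps$. As $\omega\to0$, dilated test functions give $S(\omega)\to0$. Then $\|g_2\|_{H^s}\to0$, so $\|g_1\|_{p+1}>1/2$ for small $\omega$.

Consider the frequencies that admit a minimizer with $\|g_1\|_{p+1}<1/2$, and those that admit one with $\|g_1\|_{p+1}>1/2$. These two sets are nonempty and cover $(0,1]$. They are closed in $(0,1]$, by the compactness of minimizers in $L^{p+1}$. Hence they intersect.
\end{proof}

\section{Ground states on the line: Proof of Theorem \ref{T6}}\label{s6}

Here we use Theorem~\ref{T1} for all the combinations of an even solution with $u'$. This shows that the even solution moves the level points of $u$ in a monotone way. We then write the equations as double integrals over pairs of level points, a point of view close to that of \cite{DYY,JZZ}.

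Let $u$ be a ground state of \eqref{nls} with Morse index one. Put $v=-u'$ on $(0,\infty)$, and write $v_x=v(x)$. The function $v$ is bounded, continuous, and integrable, and it is positive on a dense open set. Define
\[
\Gamma(r)=\frac\omega2+\int_r^\infty K,\qquad G(r)=rK(r),\qquad \varsigma=G/\Gamma .
\]
The function $\Gamma$ is log-convex, being an integral of log-convex functions. By \eqref{K3}, $\varsigma$ is nonincreasing, and it tends to zero at infinity. For a weight $g$ and $a\ge0$, set
\[
\F_g(a)=\iint_{x>a,\ y>0}v_xv_y\,g(x+y)\,dx\,dy-\iint_{0<y<a<x}v_xv_y\,g(x-y)\,dx\,dy .
\]
Both integrals are finite for $g=\Gamma$ and $g=G$, since these weights are bounded at infinity and $\int_0^1rg(r)\,dr<\infty$.

If $K$ is cut off near the origin, an integration by parts gives
\begin{equation}\label{rep}
(L+\omega)u(x)=\int_\R u'(y)\sgn(x-y)\,\Gamma(|x-y|)\,dy,
\end{equation}
with $\Gamma$ modified accordingly. As the cut-off is removed, the left side converges to $u^p$ in $L^2$, and the modified weights increase to $\Gamma$. Multiply \eqref{rep} by $v$ and integrate over $x>a$. The region $x,y>a$ cancels by antisymmetry, and in the limit
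\begin{equation}\label{ham}
\F_\Gamma(a)=\int_a^\infty v\,u^p>0 .
\end{equation}
This is a form of the Hamiltonian identity, known for the fractional Laplacian from \cite{CaS}. The next lemma takes the place of scale invariance.

\begin{lemma}\label{flux}
Let $\mu=\F_G(0)/\F_\Gamma(0)$. Then $\F_G(a)<\mu\,\F_\Gamma(a)$ for all $a>0$.
\end{lemma}

\begin{proof}
We have $\F_g(a)=\int_a^\infty v_x\big(O_g(x)-I_g(x)\big)dx$, where
\[
O_g(x)=\int_a^\infty v_y\,g(x+y)\,dy,\qquad I_g(x)=\int_0^av_y\big(g(x-y)-g(x+y)\big)dy .
\]
Let $\sigma=O_G/O_\Gamma$. The monotonicity of $\varsigma$ gives $\sigma(x)\le\varsigma(x+a)$ and $I_G(x)\ge\varsigma(x+a)I_\Gamma(x)$. Since $I_\Gamma\ge0$,
\begin{equation}\label{cheb}
\F_G(a)\le\int_a^\infty\sigma\,\Big(1-\frac{I_\Gamma}{O_\Gamma}\Big)\,v\,O_\Gamma\,dx .
\end{equation}

For any interval $B\subset(0,\infty)$, the mean of $\varsigma(x+y)$ over $y\in B$ with weight $v_y\Gamma(x+y)$ is nonincreasing in $x$. Indeed, $\varsigma$ is nonincreasing, and by log-convexity the weight shifts towards larger $y$ as $x$ grows. In particular $\sigma$ is nonincreasing.

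The quotient $I_\Gamma/O_\Gamma$ is nonincreasing too. To see this, note that $I_\Gamma$ is a positive superposition of the functions $K(x+t)$ with $|t|<a$, while $O_\Gamma$ is one of the functions $\Gamma(x+y)$ with $y>a$. For such $t$ and $y$, both factors in
\[
\frac{K(x+t)}{\Gamma(x+y)}=\frac{\varsigma(x+t)}{x+t}\cdot\frac{\Gamma(x+t)}{\Gamma(x+y)}
\]
are nonincreasing in $x>a$.

Chebyshev's inequality in \eqref{cheb} now gives $\F_G(a)\le\mu_a\F_\Gamma(a)$. Here $\mu_a$ is the mean of $\varsigma(x+y)$ over $(a,\infty)^2$ with weight $v_xv_y\Gamma(x+y)$, so that $\mu_0=\mu$. By the monotonicity of the partial means, enlarging first the range of $x$ and then that of $y$ from $(a,\infty)$ to $(0,\infty)$ increases this mean. The increase is strict, because the partial means are positive and tend to zero. Thus $\mu_a<\mu$, and we conclude by \eqref{ham}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T6}]
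By Lemma~\ref{nonrad}, it suffices to exclude an even solution $\varphi\not\equiv0$ of the linearized equation. By Theorem~\ref{T1} we may assume that $\varphi\ge0$ on $(0,R)$ and $\varphi\le0$ on $(R,\infty)$. Choose $x_0\in(0,R)$ and $x_3>R$ with $\varphi(x_0)>0>\varphi(x_3)$.

\emph{Step 1: $\eta=\varphi/v$ is nonincreasing on $\{v>0\}$.} Suppose that $\eta(x_1)<t<\eta(x_2)$ with $0<x_1<x_2$. We can take $t\ne0$. The solution $\varphi+tu'$ equals $\varphi(x)-tv(x)$ at $x>0$ and $\varphi(x)+tv(x)$ at $-x$. If $t>0$, it has the signs $+,-,+,-$ at $-x_2<x_1<x_2<x_3$. If $t<0$, it has the signs $-,+,-,+$ at $-x_1<x_0<x_1<x_2$. Both cases contradict Theorem~\ref{T1}.

In particular $\eta$ is locally bounded in $(0,\infty)$. So it extends to a nonincreasing function with $\varphi=\eta v$ everywhere in $(0,\infty)$.

\emph{Step 2: two identities.} For $g=\Gamma$ or $g=G$, let
\[
\PP(g)=\frac14\iint_{\R^2}\big(\varphi(x)u'(y)-\varphi(y)u'(x)\big)\sgn(x-y)\,g(|x-y|)\,dx\,dy .
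\]
The integral converges absolutely. For $|x-y|>1$ this holds because $\varphi,u'\in L^1$. For $|x-y|\le1$ we have $g\le CrK$ by \eqref{K3}, and we use the Cauchy--Schwarz inequality with $\varphi,u'\in\HH$.

By \eqref{rep} and \eqref{Lu}, $\PP(\Gamma)=\frac12\int\varphi u^p=0$. Next, both $\varphi$ and $u'$ solve the linearized equation. Hence, for bounded Lipschitz $\xi$,
\begin{align*}
0&=\E(\varphi,\xi u')-\E(u',\xi\varphi)\\
&=\frac12\iint\big(\varphi(x)u'(y)-\varphi(y)u'(x)\big)\big(\xi(x)-\xi(y)\big)K(x-y)\,dx\,dy .
\end{align*}
Taking truncations of $\xi(x)=x$ and using dominated convergence, we get $\PP(G)=0$.

\emph{Step 3.} By parity,
\[
\PP(g)=\iint_{x,y>0}\eta(x)\,v_xv_y\,g(x+y)\,dx\,dy+\iint_{0<y<x}\big(\eta(y)-\eta(x)\big)v_xv_y\,g(x-y)\,dx\,dy .
\]
This expression is linear in $\eta$. It equals $\F_g(0)-\F_g(a)$ for $\eta=1_{(0,a)}$, and $-\F_g(a)$ for $\eta=-1_{(a,\infty)}$.

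Take $\delta=\mu\Gamma-G$, so that $\F_\delta(0)=0$, and set $\F_\delta(\infty)=0$. Let $a(t)\in[0,\infty]$ be the length of the interval $\{\eta>t\}$. We write $\eta$ as the integral of $1_{(0,a(t))}$ over $t>0$ and of $-1_{(a(t),\infty)}$ over $t<0$. Fubini's theorem, applied to $\Gamma$ and to $G$ separately, gives
\[
0=\PP(\delta)=-\int_\R\F_\delta\big(a(t)\big)\,dt .
\]
By Lemma~\ref{flux}, the integrand is nonnegative. It is positive for $t$ near zero, where $0<a(t)<\infty$. This contradiction completes the proof.
\end{proof}

\end{document}
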